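# Potential diagonalizability for generic tame types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that potentially crystalline representations with regular Hodge–Tate weights and generic tame inertial type are potentially diagonalizable. The dimension is arbitrary, the genericity bound is explicit, and the reduction may be wildly ramified. The same holds for regular crystalline representations with weights in $[0,h]$ when $e(h+1)\le p-1$. We also prove that the domain theorem of Le, Le Hung, Levin and Morra needs only combinatorial genericity, as they conjectured. We deduce automorphy lifting and a generic case of the weight part of Serre's conjecture in all dimensions.

## 1. Introduction

Let $K/\mathbb Q_p$ be finite with ramification index $e$, and let $n\ge2$. A potentially crystalline $\rho:G_K\to \mathrm{GL}_n(\overline{\mathbb Q}_p)$ is *potentially diagonalizable* if, over a finite extension of $K$, it lies on the same component of a crystalline lifting ring as a sum of characters [BLGGT, §1.4]. The property is independent of the lattice and insensitive to finite extension of $K$. It is the local hypothesis in the main automorphy lifting theorems, and it is an open problem whether it always holds.

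Call $\rho$ *regular of width $\le h$* if, at each embedding of $K$, its Hodge–Tate weights are distinct and lie in an interval of length $h$.

For $x\in\mathbb Z_{(p)}/\mathbb Z$, let $\omega^x$ be the character $\sigma\mapsto\sigma(\pi^x)/\pi^x$ of $I_K$, where $\pi$ is a uniformizer. Write $\|\cdot\|$ for the distance to $\mathbb Z$. We call $\bigoplus_a\omega^{x_a}$ *$c$-generic* if
$$\|p^i(x_a-x_b)\|\ge \frac{c}{p-1}\qquad\text{for all } i\ge0 \text{ and } a\ne b .$$
We call it *weakly $c$-generic* if $c\le p-1$ and the inequality holds whenever $x_a\neq x_b$. A residual representation $\bar\rho$ is *$c$-generic* if $\bar\rho^{\rm ss}|_{I_K}$ is. The combinatorial $c$-genericity of [LLLM] implies ours.

**Theorem A.** *Let $\rho$ be de Rham, regular of width $\le h$, with tame inertial type $\tau$. Suppose that either*

1. *$\rho$ is potentially crystalline and $\tau$ is weakly $e(h+1)$-generic, or*
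2. *$\bar\rho$ is $e(2h+1)$-generic.*

*Then $\rho$ is potentially crystalline and potentially diagonalizable. In particular, every crystalline $\rho$ that is regular of width $\le h$ is potentially diagonalizable if $e(h+1)\le p-1$.*

**Theorem B.** *Let $K$ be unramified, $\bar\rho$ tamely ramified, $\tau$ a tame type, and $\mu$ a regular Hodge type of width $\le h$. Suppose that $\bar\rho$ is $(2h+1)$-generic or that $\tau$ is $(3h+1)$-generic. Then the potentially crystalline lifting ring $R^{\mu,\tau}_{\bar\rho}$ is a domain or zero.*

The global consequences are in §8.

### Previous results

Potential diagonalizability was known in the following main cases.

- Triangular representations and Fontaine–Laffaille representations [BLGGT].
- Crystalline representations over unramified $K$ with weights in $[0,p-1]$ [GL], or in $[0,p]$ under a hypothesis on $\bar\rho$ [Ba1]. The ramified version [Ba2] restricts most embeddings to weights in $[0,1]$.
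- Two-dimensional potentially Barsotti–Tate representations, by Kisin and Gee (see [GK]).
- Three-dimensional potentially crystalline representations with weights $(0,1,2)$ and $p\ge5$, by Bartlett, Le Hung and Levin [BLL].

For general $n$ and unramified $K$, Le, Le Hung, Levin and Morra [LLLM] proved the conclusion of Theorem B when an inexplicit polynomial in the parameters of $\tau$ is nonzero mod $p$. They conjectured that combinatorial genericity suffices [LLLM, §1.3]. Under a condition of the same inexplicit kind, they proved the weight part of Serre's conjecture for *tame* $\bar\rho$. Breuil–Mézard cycle identities in ranges comparable to ours are proved in [FL] and [PY].

Theorem A allows every dimension, non-minimal weights, ramified $K$ and wildly ramified $\bar\rho$. It does not treat arbitrary types, so it does not contain [BLL].

### Method

Our argument has some parallels with Gao's note [Gao]. He triangularizes the reduction of the Kisin module and matches its diagonal exponents with the Hodge–Tate weights through a Weyl group element. He controls the Galois action by using that Frobenius multiplies valuations by $p$. He then replaces $\rho$ by a lift built from crystalline characters.

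In our range the exponents are only an *average* of permutations of the weights, which becomes a sum after tame base change. We must also make the replacement through connected families. There are three main steps.

1. An exact model of the monodromy condition (§4).
2. A minimum principle, which shows that tubes in this model are connected (§5).
3. A second family, with a pole allowed at $u=0$, which reaches a sum of characters (§6).

Approximate models and dimension counts like Lemma 5.1 appear in [LLLM], [Ba3] and [PY]. Loop rotation is used in equal characteristic in [LLLM]. Torus fixed points and ramified base change are used in [BLL].

## 2. Families of crystalline representations

Let $\mathcal O\subset\overline{\mathbb Q}_p$ be the ring of integers of a finite extension of $\mathbb Q_p$, enlarged whenever needed. Its maximal ideal is $\mathfrak m$ and its residue field is $\mathbb F$. Points are $\overline{\mathbb Q}_p$-points, and connected means geometrically connected. For $\nu\in\mathbb Z^n$, put $u^\nu=\mathrm{diag}(u^{\nu_a})$ and $|\nu|=\sum\nu_a$.

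Let $L=L_0(\varpi)$, where $L_0$ is unramified of degree $f$, $\varpi^d=p$, and $p\nmid d$. Put $E=u^d-p$ and $\mathfrak S=\mathcal O_{L_0}[[u]]$. Modules over $\mathcal O_{L_0}\otimes\mathcal O$ split into components $j\in\mathbb Z/f$, and $\varphi$ maps component $j-1$ to component $j$. On power series with coefficients in an $\mathcal O$-algebra, $\varphi$ is the substitution $u\mapsto u^p$.

Embeddings of $L$ are pairs $(j,x)$ with $E(x)=0$. Fix weights $\mu_{j,x}\in\mathbb Z^n$ with entries in $[0,h]$. For an admissible filtered $\varphi$-module $D$ over $L$, let $V(D)$ be the contravariantly associated crystalline representation.

We use these results of Kisin [Ki1, §1.2, 1.3.8, 1.3.13].

- A filtered $\varphi$-module $D$ with nonnegative jumps embeds $\varphi$-equivariantly in a $\varphi$-module $\mathcal M(D)$ on the open unit disc. The linearized Frobenius of $\mathcal M(D)$ is invertible away from $E=0$.
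- On $|u|\le|\varpi|$, the bundle $\mathcal M(D)$ is the modification of the trivial bundle $D$ generated at the roots of $E$ by the $E^{-k}\mathrm{Fil}^k$.
- $D$ is admissible if and only if $\mathcal M(D)$ is étale over the Robba ring. It then descends to a Kisin module $\mathfrak M$ over $\mathfrak S$.

A matrix $Y$ is *horizontal of type $\mu$ at $x$* if
$$Y\in \mathrm{GL}_n(\overline{\mathbb Q}_p[[u-x]])\,(u-x)^\mu\, \mathrm{GL}_n(\overline{\mathbb Q}_p).$$
Its *flag* is the filtration $F^k=\{\xi\in\overline{\mathbb Q}_p^{\,n}:(u-x)^k\mid Y\xi\}$, which has jumps $\mu$. Note that $Y'Y^{-1}$ has at most a simple pole at $x$. A tuple $(Y_j)$ is *horizontal* if each $Y_j$ is horizontal of type $\mu_{j,x}$ at each root $x$ of $E$.

Let $X=\mathrm{Sp}\,\mathcal A$ be a reduced affinoid. Put
$$R=\mathcal A^\circ,\quad \bar R=R/\mathcal A^{\circ\circ},\quad \mathfrak S_R=\mathbb Z_p[[u]]\hat\otimes R,\quad z=u/\varpi,\quad \mathcal T=\mathcal A\langle z\rangle .$$
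Here $\varpi$ is viewed as a coefficient, and tensor products are $p$-adically completed.

A *frame* over $X$ consists of matrices
$$A_j\in M_n(\mathfrak S_R[1/u]),\qquad \Xi_j\in M_n(\mathcal T[1/u]),\qquad C_j\in \mathrm{GL}_n(\mathcal A)$$
with the following properties.

- $A_j$ is invertible over $\mathfrak S_R[1/(uE)]$, and $A_j\varphi(\Xi_{j-1})=\Xi_jC_j$.
- At each point of $X$, the tuple $(\Xi_j)$ is horizontal, and it is invertible on $0<|u|\le|\varpi|$ away from $E=0$.

Each point $y$ gives a filtered $\varphi$-module $D_y$, with Frobenius matrices $C_j(y)$ and with the flags of $\Xi_j(y)$ as filtrations.

The frame is *residually constant* if one of the following holds:

- the reductions $\bar A_j$ have entries in $\mathbb F((u))$;
- they lie in $\mathrm{GL}_n(\bar R)$, and $\bar A_f\cdots\bar A_1$ is unipotent.

**Proposition 2.1.** *Suppose $X$ is connected and carries a residually constant frame. Then every $D_y$ is admissible, and the $V(D_y)$ are the fibres of a continuous representation $G_L\to\mathrm{GL}_n(\mathcal A)$. If one fibre is potentially diagonalizable, then all are.*

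*Proof.* **Periods.** Let $\mathbb W=W(\mathbb C_p^\flat)\supset A_{\inf}$, with $u=[\varpi^\flat]$. View $(A_j)$ as a single matrix $A$ over $\mathbb W\hat\otimes R$. We claim that there is $\Omega\in\mathrm{GL}_n(\mathbb W\hat\otimes R)$ with $\varphi(\Omega)=\Omega A$.

Work first over $\bar R$. In the first case of residual constancy, the claim is Fontaine's theory of étale $\varphi$-modules. In the second case a power of Frobenius is the identity, so the claim follows from Galois descent for a finite field, after enlarging $\mathbb F$. The solution lifts through the powers of $\mathcal A^{\circ\circ}$, because $\varphi-1$ is surjective on $\mathbb C_p^\flat$.

If $A^+$ has entries in $A_{\inf}\hat\otimes R$, then so does every solution of $\varphi(w)=wA^+$. Indeed, on $(\mathbb C_p^\flat/\mathcal O_{\mathbb C_p^\flat})\otimes R/p$, Frobenius multiplies pole orders by $p$, while $A^+$ does not increase them. Hence $w\mapsto\varphi(w)-wA^+$ is injective modulo $A_{\inf}\hat\otimes R$.

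Apply this to $u^k\Omega$ with $k$ large. It follows that $\Omega\Xi$ has entries in $\mathcal B\hat\otimes\mathcal A$, where $\mathcal B=u^{-k'}B^+_{\max}$ for some $k'$. The Banach space $\mathcal B$ has a continuous $G_L$-action.

**Fibres.** Fix $y$. The Frobenius equation extends $\Xi(y)$ to the punctured open unit disc. There it identifies $\mathcal M(D_y)$ with the $\varphi$-module defined by $A(y)$. This holds on $0<|u|\le|\varpi|$ by the definition of the flags, and it propagates outward by Frobenius. So $\mathcal M(D_y)$ is étale and $D_y$ is admissible.

Étale descent to the bounded Robba ring is unique [Ke, Theorem 6.3.3]. Hence elements of the Kisin module $\mathfrak M$ have coordinates that are bounded near $|u|=1$. These coordinates are meromorphic at $0$, so they lie in $\mathfrak S[1/u]\otimes\overline{\mathbb Q}_p$.

Each row $w$ of $\Omega(y)$ therefore defines a $\varphi$-equivariant map on $\mathfrak M$. By the integrality argument above, it takes values in $A_{\inf}\otimes\overline{\mathbb Q}_p$. Extend it to $\mathcal M(D_y)$ and restrict to $D_y$. The resulting map $w\Xi(y):D_y\to B^+_{\max}\otimes\overline{\mathbb Q}_p$ respects $\varphi$. It respects filtrations because $E$ generates $\mathrm{Fil}^1B^+_{\rm dR}$. Thus the $n$ independent rows of $\Omega\Xi(y)$ form a basis of $V(D_y)$.

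**The family.** The rows of $\Omega\Xi$ define $\iota:\mathcal A^n\to\mathcal B^n\hat\otimes\mathcal A$, which is injective on every fibre. In an orthonormal basis of $\mathcal B$, its $n\times n$ minors generate the unit ideal. So $\iota$ has a continuous left inverse $\kappa$. Then $\sigma\mapsto\kappa\sigma\iota$ is continuous and specializes to $V(D_y)$ at every $y$. It is a representation because $\mathcal A$ is reduced.

An open subgroup $G_{L'}$ maps into $1+pM_n(R)$. This gives a map to $R$ from the lifting ring of the trivial representation of $G_{L'}$. The map factors through the crystalline quotient of the given weights, since it does so at every point. That quotient has regular generic fibre [Ki2, Theorem 3.3.8]. So the connected space $X$ maps into one irreducible component. ∎

## 3. Diagonal reduction

Let $\rho$ be as in Theorem A. After twisting by a crystalline character, its weights lie in $[0,h]$. Either hypothesis forces $e<p$.

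We can therefore choose $L\supset K$ as in §2 so that $L_0$ contains the $d$-th roots of unity, $\rho|_{G_L}$ is semistable, and $\bar\rho^{\rm ss}|_{G_L}$ is trivial. Replace $K$ by $KL_0=L_0(\varpi^r)$, where $r=d/e$. Then $\Delta=\mathrm{Gal}(L/K)$ is cyclic of order $r$, and $\bar\rho$ is triangular. Write
$$\tau=\bigoplus\omega^{x_a},\qquad \bar\rho^{\rm ss}|_{I_K}=\bigoplus\bar\omega^{y_a}.$$

A stable lattice in $\rho$ has a Kisin module $\mathfrak M=\bigoplus\mathfrak M_j$ over $L$ of height $\le h$ [Ki1]. By functoriality it carries descent data for $\Delta$. Equivalently, each $\mathfrak M_j$ is a free $\mathbb Z/r$-graded $\mathcal O[[u]]$-module, where $\deg u=1$ and $\varphi$ multiplies degrees by $p$.

The module $(\mathfrak M/u)[1/p]$ is the Dieudonné module $D$ of $\rho|_{G_L}$. So the degrees $b_{j,a}$ of a homogeneous basis satisfy
$$\{b_{j,a}/r\}_a=\{-p^jx_a\}_a$$
as multisets in $\mathbb Q/\mathbb Z$. In particular $\{pb_{j-1,a}\}_a=\{b_{j,a}\}_a$.

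Call a tuple $(B_j)$ *graded* if all exponents in $(B_j)_{ab}$ are congruent to $pb_{j-1,b}-b_{j,a}$ modulo $r$. Frobenius matrices in homogeneous bases are graded.

**Proposition 3.1.** *There are homogeneous bases of the $\mathfrak M_j[1/p]$ and vectors $\ell_j\in\mathbb Z^n$ such that the Frobenius matrices $A_j$ and the matrices $E^hA_j^{-1}$ lie in $M_n(\mathcal O[[u]])$, and*
$$A_j\equiv u^{\eta_j}\pmod{\mathfrak m},\qquad \eta_j=p\ell_{j-1}-\ell_j,\qquad 0\le\ell_{j,a}\le \frac{dh}{p-1}.\tag{1}$$
*Moreover, if one of $\bar\rho$ and $\tau$ is $c$-generic, the other is $(c-eh)$-generic.*

*Proof.* A stable flag of $\bar\rho$ gives a saturated graded $\varphi$-stable flag of $\mathfrak M/\mathfrak m$. After inverting $u$, its $a$-th piece is the trivial $\varphi$-module. That module has homogeneous generators $\varepsilon_{j,a}$ of degree $-rp^jy_a$, with $\varphi(\varepsilon_{j-1,a})=\varepsilon_{j,a}$.

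The piece itself is generated by elements $u^{\ell_{j,a}}\varepsilon_{j,a}$. The height condition gives $0\le p\ell_{j-1,a}-\ell_{j,a}\le dh$. Taking the largest and the smallest $\ell_{j,a}$ gives the bounds in (1).

Lift these generators to homogeneous bases adapted to the flag. Then $A_j$ and $E^hA_j^{-1}$ are upper triangular mod $\mathfrak m$, and $\bar A_j$ has diagonal $u^{\eta_j}$. Enlarge $\mathcal O$ and multiply the $a$-th basis vector by $\alpha^a$, where $\alpha$ has sufficiently small positive valuation. The $(a,b)$ entries are multiplied by $\alpha^{b-a}$, so all off-diagonal entries now reduce to zero.

Finally, $b_{j,a}/r=-p^jy_a+\ell_{j,a}/r$ and $0\le\ell_{j,a}/r\le eh/(p-1)$. This gives the last assertion. ∎

In case (2) of Theorem A, the type $\tau$ is therefore $e(h+1)$-generic. Its characters are distinct, so the nilpotent monodromy operator, which commutes with inertia, is zero. **Thus case (2) reduces to case (1), which we now assume.**

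Let $\Sigma$ be the set of integers congruent mod $r$ to some $b_{j,a}-b_{j,b}$. Let $t$ be its least positive element, and put $\delta=t/d$. We have $\Sigma=-\Sigma$, and $k\in\Sigma$ if and only if $pk\in\Sigma$. Together with weak genericity, this gives
$$(p-1)\delta\ge h+1,\qquad\text{and}\qquad p\nmid k\ \text{ if }k\in\Sigma\text{ and }0<k<pt.\tag{2}$$
Graded tuples, and degree-preserving endomorphisms of the $\mathfrak M_j$, have all their exponents in $\Sigma$.

## 4. An exact model

A *model* over $X$ is a graded tuple $(B_j)$, horizontal at every point of $X$, with $B_j$ and $E^hB_j^{-1}$ in $M_n(\mathfrak S_R)$. Put $C_j=B_j(0)$. Let $D(B)$ be the family of filtered $\varphi$-modules with Frobenius matrices $C_j$ and with the flags of $B_jC_j^{-1}$.

**Proposition 4.1.**

(a) *For every model $B$ there is a frame with $\bar A_j=\bar B_j$ whose filtered $\varphi$-modules are those of $D(B)$.*

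(b) *There is a model $B$ over a point with $B_j\equiv u^{\eta_j}\pmod{\mathfrak m}$ and $D(B)\cong D$.*

Let $v$ be the Gauss valuation on $\mathcal T$, so that $v(p)=1$ and $v(u^t)=\delta$. Put $\partial=u\,d/du$. We use
$$v(C_j^{-1})\ge-h,\qquad v(\varphi(Y))\ge v(Y)+(p-1)\delta\quad\text{if }u^t\mid Y.\tag{3}$$
In Weierstrass division by $E^k=p^k(z^d-1)^k$, the remainder of $Y$ has valuation at least $v(Y)$, and the quotient at least $v(Y)-k$. Both operations preserve $\mathcal O[[u]]$.

**Lemma 4.2.** *Let $S\in1+u^tM_n(\mathcal T)$ have exponents in $\Sigma$. Suppose $v(S-1)\ge\delta-h$ and $E\,\partial S=u^t\psi S$ with $v(\psi)\ge0$. Then $v(\varphi(S)-1)\ge p\delta-1$.*

*Proof.* Write $S=\sum S_ku^k$. For $k\ge2t$,
$$v(S_ku^{pk})\ge\delta-h+2(p-1)\delta\ge p\delta .$$
For $t\le k<2t$, the matrix $kS_k$ is the coefficient of $u^k$ in $u^t\psi/E$. If $S_k\ne0$, then $p\nmid k$ by (2). So $v(S_ku^k)\ge\delta-1$, and (3) finishes the proof. ∎

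*Proof of Proposition 4.1.* Consider the complete group
$$\mathcal G=\{G\in1+u^tM_n(\mathcal T):v(G-1)\ge p\delta-1\}.$$
For $G\in\mathcal G$, let $G^\natural\in\mathcal G$ be its remainder modulo $u^tE^h$. It has degree less than $t+dh$. Since $p\delta-1\ge\delta+h$, the coefficient of $u^k$ in $G^\natural-1$ has valuation at least $\delta+h-k/d\ge1/d$. Hence
$$G^\natural\in1+\varpi M_n(R[u]).\tag{4}$$
Also $(G^\natural)^{-1}G\equiv1\pmod{E^h}$. So whenever $B_j$ and $E^hB_j^{-1}$ are integral,
$$B_j(G^\natural)^{-1}G\in\mathrm{GL}_n(\mathcal T)\,B_j.\tag{5}$$

(a) Horizontality shows that $E\,\partial B_j\,B_j^{-1}$ has no poles. It is integral by Weierstrass division, and it is divisible by $u^t$. So Lemma 4.2 applies to $S_j=B_jC_j^{-1}$ and gives $\varphi(S_j)\in\mathcal G$. Consider the equations
$$G_{j+1}=\varphi(S_j)\,\varphi\big(C_j(G_j^\natural)^{-1}G_jC_j^{-1}\big).\tag{6}$$
By (3), the right side defines a self-map of $\mathcal G^f$ that raises valuations of differences by at least $(p-1)\delta-h\ge1$. Let $(G_j)$ be its unique fixed point. Put
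$$A_j=B_j(G_j^\natural)^{-1},\qquad \Xi_j=A_jG_jC_j^{-1}.$$
Equation (6) says that $G_{j+1}=\varphi(\Xi_j)$. By (4) and (5), this is the required frame.

(b) Take $A_j$ from Proposition 3.1, and put $C_j=A_j(0)$. Let $\Xi_j$ be the matrix of $D\subset\mathcal M(D)$, normalized by $\Xi_j(0)=1$. These form a frame, and $\Xi_j$ has exponents in $\Sigma$. We check the hypotheses of Lemma 4.2 for $\Xi_j$.

First,
$$\Xi_j-1=(A_j-C_j)C_j^{-1}+A_j\varphi(\Xi_{j-1}-1)C_j^{-1}.$$
So $\alpha=\min_jv(\Xi_j-1)$ satisfies $\alpha\ge\min(\delta-h,\alpha+1)$. Hence $\alpha\ge\delta-h$.

Next, $\psi_j=u^{-t}E\,\partial\Xi_j\,\Xi_j^{-1}$ lies in $M_n(\mathcal T)$ by horizontality. With $A_j^*=E^hA_j^{-1}$, differentiating the Frobenius equation gives
$$E^{h-1}\psi_j=u^{-t}\partial A_j\,A_j^*+u^{(p-1)t}\frac{p}{\varphi(E)}A_j\varphi(\psi_{j-1})A_j^* .$$
The first term is integral, and $p/\varphi(E)\in\mathcal T$ has valuation $0$. Take Weierstrass quotients by $E^{h-1}$. Then $\beta=\min_jv(\psi_j)$ satisfies $\beta\ge\min(0,\beta+2)$, so $\beta\ge0$.

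The lemma gives $G_j:=\varphi(\Xi_{j-1})\in\mathcal G$. By (4) and (5), $B_j=A_jG_j^\natural$ is the required model. These $G_j$ solve (6), so construction (a) recovers the original frame. ∎

## 5. Connectedness

### Polynomial models

Let $R'$ be an $\mathcal O$-algebra. A matrix $P\in M_n(R'[z])$ is *$\nu$-monic* if
$$Pz^{-\nu}\in1+z^{-1}M_n(R'[z^{-1}]).$$
By division with remainder, taking row spans identifies these matrices with the submodules of $R'[z]^n$ whose quotient has basis $\{z^ke_b:k<\nu_b\}$. So the affine space of $\nu$-monic matrices is open in a Quot scheme.

Fix $j$, and write $\eta=\eta_j$. For $\zeta^d=1$, write $\mu_\zeta=\mu_{j,\zeta\varpi}$. Comparing determinants in (1) gives $|\eta|=\sum_\zeta|\mu_\zeta|$. By regularity, the filtrations with jumps $\mu_\zeta$ form the full flag scheme $\mathrm{Fl}$. For a tuple $F=(F_\zeta)$ of such filtrations, put
$$\Lambda(F)=\{\text{rows }w\in R'[z]^n:\ wF_\zeta^k\subset(z-\zeta)^kR'[z]\ \text{ for all }\zeta\text{ and }k\ge0\}.$$
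The $\zeta$ are distinct mod $\mathfrak m$, so the quotient by $\Lambda(F)$ is locally free of rank $|\eta|$. The module $\Lambda(F)$ determines $F$. Thus $F\mapsto\Lambda(F)$ is a proper monomorphism to the Quot scheme, hence a closed immersion.

Let $\mathcal Z$ be the $\mathcal O$-scheme of graded $\eta$-monic matrices $\hat P$ whose row span is some $\Lambda(F)$. It is closed in an affine space. The grading condition says that $F$ is $\Delta$-equivariant, and $\Delta$ acts freely on the $\zeta$ with $e$ orbits. So $\mathcal Z$ is open in $\mathrm{Fl}^e$, of relative dimension
$$N=e\binom n2 .$$

The substitution $P(u)=\hat P(u/\varpi)\varpi^\eta$ identifies the generic fibre of $\mathcal Z$ with the variety $Z_j$ of graded, $\eta$-monic, horizontal matrices in $u$. For $|c|\ge|\varpi|$, define the affinoid
$$Z_{j,c}=\{P\in Z_j:\ P_c(z):=P(cz)c^{-\eta}\text{ has integral coefficients}\}.$$
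The union of the $Z_{j,c}$ with $|c|<1$ is the *tube* $\{P\in Z_j: P\equiv u^\eta\}$.

For $P\in Z_{j,c}$, put $E_c=z^d-p/c^d$. Then
$$\det P_c=\prod_\zeta(z-\zeta\varpi/c)^{|\mu_\zeta|}.$$
The matrices $E_c^hP_c^{-1}$ and $E_cP_c'P_c^{-1}$ are polynomial. They are integral because $\det P_c$ is monic.

So if $|c|>|\varpi|$, the reduction of $P_c$ lies in the following closed subset $\mathcal C$ of the space of graded $\eta$-monic matrices over $\overline{\mathbb F}_p$:
$$\mathcal C=\{Q:\ \det Q=z^{|\eta|},\ \text{ and } z^{dh}Q^{-1},\ z^dQ'Q^{-1}\text{ are polynomial}\}.$$
The set $\mathcal C$ is stable under the $\mathbb G_m$-action $Q\mapsto Q(\lambda z)\lambda^{-\eta}$, which contracts it to $z^\eta$ as $\lambda\to\infty$. Hence **every irreducible component of $\mathcal C$ contains $z^\eta$.**

**Lemma 5.1.** $\dim\mathcal C\le N$.

*Proof.* We bound the number of $\mathbb F_q$-points. A point $Q$ is determined by its row span $\Lambda\subset\mathbb F_q[[z]]^n$. This lattice contains $z^{dh}\mathbb F_q[[z]]^n$ and is stable under $z^d\,d/dz$.

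The lattice is graded if we give $e_a$ the degree $c_a=-pb_{j-1,a}$. The rows of $Q$ have degrees $-b_{j,a}$. So the degrees of any homogeneous basis of $\Lambda$ are a permutation of the $c_a$.

Order the monomials $z^ke_a$ lexicographically by $(k,a)$, and take the reduced echelon basis of $\Lambda$ with respect to smallest monomials. It consists of the rows of a matrix $z^{\mathbf k}U$ with these properties:

- $0\le k_a\le dh$ and $U_{aa}=1$;
- for $a\ne b$, the entry $U_{ab}$ is a polynomial of degree less than $k_b-k_a$, and so vanishes unless $k_a<k_b$.

This basis is homogeneous by uniqueness. So the exponents in $U_{ab}$ are congruent to $c_a-c_b$ mod $r$, and row $a$ has degree $c_a'=k_a+c_a$.

Stability under $z^d\,d/dz$ says that $(U'U^{-1})_{ab}$ is divisible by $z^{k_b-k_a-d}$. This entry is $U_{ab}'$ plus an expression in entries of $U$ with smaller gaps $k_{b'}-k_{a'}$. By (2), every positive exponent allowed in $U_{ab}$ is prime to $p$, since $dh<pt$.

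By induction on the gap, $U$ is therefore determined by the coefficients of $z^m$ in the $U_{ab}$ with
$$m=0\qquad\text{or}\qquad k_b-k_a-d<m<k_b-k_a .$$
The exponent $0$ is allowed only if $c_a=c_b$. The interval contains $e$ integers of the required class mod $r$, or $e-1$ if $c_a'=c_b'$. So the unordered pair $\{a,b\}$ contributes at most
$$e+\mathbf 1_{c_a=c_b}-\mathbf 1_{c'_a=c'_b}$$
free coefficients. Since $(c_a')$ is a permutation of $(c_a)$, these bounds sum to $N$.

There are finitely many choices of $\mathbf k$. Hence $\#\mathcal C(\mathbb F_q)=O(q^N)$, and the Lang–Weil estimate gives the lemma. ∎

### The minimum principle

**Proposition 5.2.** *Every connected component of $Z_{j,c}$ meets $Z_{j,\varpi}$. Consequently $Z_{j,c}$ is connected or empty.*

*Proof.* Give the coefficient $P_{ab,k}$ of $u^k$ in $P_{ab}$, for $k<\eta_b$, the weight $\eta_b-k$. Put
$$\Phi(P)=\max\Big(|\varpi|,\ \max_{a,b,k}|P_{ab,k}|^{1/(\eta_b-k)}\Big).$$
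Then $Z_{j,c}=\{\Phi\le|c|\}$.

Let $Y$ be a connected component of $Z_{j,c}$. The function $\Phi$ attains its minimum $|c_0|$ on $Y$. To see this, cover $Y$ by the finitely many rational domains on which one term dominates, and apply the maximum principle to the inverse of that term.

Suppose $|c_0|>|\varpi|$. The set $Y_0=Y\cap Z_{j,c_0}$ is a nonempty union of connected components of $Z_{j,c_0}$. The coefficients of $P_{c_0}$ therefore embed it as a closed subspace of dimension $N$ in a unit polydisc.

Its reduction is the special fibre of its flat closure in the formal polydisc. So the reduction is Zariski closed of dimension $N$, and each of its closed points lifts to $Y_0$. It lies in $\mathcal C$. By Lemma 5.1 it contains an irreducible component of $\mathcal C$, and hence the point $z^\eta$. A lift of that point has $\Phi<|c_0|$, which is a contradiction.

So $Y$ meets $Z_{j,\varpi}$. This space is the generic fibre of the $p$-adic completion of $\mathcal Z$. It is connected because $\mathcal Z$ is open in $\mathrm{Fl}^e$. ∎

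**Corollary 5.3.** *Each $Z_{j,\varpi}$ is nonempty. For every tuple $P=(P_j)$ in the product of the tubes, $D(P)$ is admissible, and $V(D(P))$ is potentially diagonalizable if and only if $\rho$ is.*

*Proof.* Take $B$ from Proposition 4.1(b). Since $\bar B_j=u^{\eta_j}$, the quotient of $\mathcal O[[u]]^n$ by the row span of $B_j$ is $\mathcal O$-free with basis $\{u^ke_b:k<\eta_{j,b}\}$. So there is a unique factorization
$$B_j=g_jP_j^0,\tag{7}$$
where $P_j^0\equiv u^{\eta_j}$ is $\eta_j$-monic and $g_j\in1+\mathfrak mM_n(\mathcal O[[u]])$. By uniqueness, both factors respect the gradings. Thus $P_j^0$ lies in the tube, and $Z_{j,\varpi}$ is nonempty by Proposition 5.2.

Choose $|c|<1$ such that all $P_j$ and $P_j^0$ lie in $Z_{j,c}$. Let $P_j^{\rm univ}$ be the universal matrix on $Z_{j,c}$. The connected affinoid $\{|s|\le1\}\times\prod_jZ_{j,c}$ carries the model
$$\big(1+s(g_j-1)\big)P_j^{\rm univ}.$$
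This model has constant reduction $u^{\eta_j}$, and it specializes to both $B$ and $P$. Apply Propositions 4.1(a) and 2.1. ∎

## 6. Reaching a sum of characters

### The exponents as an average of permutations

Order each $\mu_{j,x}$ decreasingly, and put $\nu_j=\sum_x\mu_{j,x}$.

**Lemma 6.1.** *There is an integer $m$ prime to $p$ such that each $m\eta_j$ is a sum of $m$ permutations of $\nu_j$.*

*Proof.* Take $P\in Z_j$ and $I\subset\{1,\dots,n\}$. The principal minor $P_{I,I}$ is monic of degree $\sum_{a\in I}\eta_{j,a}$. At each root $x$, its order of vanishing is at least the sum of the $|I|$ smallest entries of $\mu_{j,x}$. Also $|\eta_j|=|\nu_j|$. These are the inequalities which say that $\eta_j$ lies in the convex hull of $S_n\nu_j$.

The smallest face containing $\eta_j$ is a product of permutohedra. The difference between $\eta_j$ and a vertex of this face is an integer combination of roots $e_a-e_b$ parallel to the face.

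For $a<b$, the number $\nu_{j,a}-\nu_{j,b}$ is $r$ times an integer in $[1,eh]$, so it is prime to $p$. Hence $\eta_j$ is a $\mathbb Z_{(p)}$-affine combination of the vertices of the face. Such combinations are dense among the real ones representing $\eta_j$, and one of the real ones has all coefficients positive. Choose a positive $\mathbb Z_{(p)}$-combination for each $j$, and clear denominators. ∎

Choose $\hat P_j\in\mathcal Z(\mathcal O)$ for each $j$, with corresponding point $P_j\in Z_{j,\varpi}$. Put $\gamma_j=\hat P_j(0)\in\mathrm{GL}_n(\mathcal O)$. The grading and (1) give
$$\hat P_j\gamma_j^{-1}\equiv1\pmod{z^t},\qquad \hat P_jz^{-\eta_j}\in1+z^{-t}M_n(\mathcal O[z^{-1}]),\qquad |\ell_{j,a}-\ell_{j,b}|<t.\tag{8}$$
The non-leading coefficients of $P_j$ are divisible by $\varpi^t$. So $\varpi^{-\ell_j}P_j\varpi^{\ell_j}$ also lies in the tube.

Let $D^0$ be the filtered $\varphi$-module of this tuple. After the change of coordinates $\varpi^{\ell_j}$, it has
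$$\text{Frobenius matrices }\ \gamma_j\varpi^{(p-1)\ell_{j-1}}\quad\text{and the flags of }\ \hat P_j\gamma_j^{-1}.\tag{9}$$
By Corollary 5.3, it remains to prove that $V(D^0)$ is potentially diagonalizable.

Replace $L$ by $L_0(\varpi^{1/m})$. This replaces $\hat P_j(z)$ by $\hat P_j(z^m)$ and multiplies $d,t,\ell_j,\eta_j$ by $m$. Statements (8) and (9) remain true. By Lemma 6.1, there are now permutations $w_{j,\zeta}$ with
$$\eta_j=\sum_{\zeta^d=1}w_{j,\zeta}\,\mu_{j,\zeta\varpi}.\tag{10}$$
In the rest of this section we impose no grading.

### Frames with a pole at the origin

A *datum at $j$* over an $\mathcal O$-algebra $R'$ is a triple $(\gamma,F,S)$. Here $\gamma\in\mathrm{GL}_n(R')$, $F\in\mathrm{Fl}^d(R')$ and $S\in1+zM_n(R'[z])$. We require:

- the rows of $Sz^{\ell_j}$ span $\Lambda(F)\cap R'[z]^nz^{\ell_j}$;
- the matrix $H=Sz^{\ell_j}\gamma z^{-p\ell_{j-1}}$ lies in $M_n(R'[z^{-1}])$, and its constant term $H(\infty)$ is invertible.

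Data are parametrized by an open subscheme $U_j\subset\mathrm{GL}_n\times\mathrm{Fl}^d$. Indeed, the quotient by $(\Lambda(F)\cap R'[z]^nz^{\ell_j})\gamma$ is locally free of rank $|\eta_j|+|\ell_j|=p|\ell_{j-1}|$. It is an open condition that this submodule be spanned by the rows of a $p\ell_{j-1}$-monic matrix $Q$. In that case $S_1=Q\gamma^{-1}z^{-\ell_j}$ is polynomial and invertible at $0$. The unique possible $S$ is $S_1(0)^{-1}S_1$, and then $H(\infty)=S_1(0)^{-1}$.

To a tuple of data we attach the filtered $\varphi$-module with Frobenius matrices $C_j=\gamma_j\varpi^{(p-1)\ell_{j-1}}$ and flags $F_j$. There are two $\mathcal O$-points of $U=\prod_j U_j$ at which every $H_j(\infty)$ equals $1$.

- **The initial point.** Take $\gamma_j$ and $F_j$ from (9), and $S_j=z^{\ell_j}\hat P_j\gamma_j^{-1}z^{-\ell_j}$. Then $H_j=z^{\ell_j}(\hat P_jz^{-\eta_j})z^{-\ell_j}$. By (8), this is a datum with $H_j(\infty)=1$. It gives $D^0$.
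- **A diagonal point.** Take the coordinate flags given by the $w_{j,\zeta}$. Define diagonal matrices $S_j$ and $\gamma_j$ by
$$S_j\gamma_j=\prod_\zeta(z-\zeta)^{w_{j,\zeta}\mu_{j,\zeta\varpi}},\qquad S_j(0)=1.$$
By (10), this is a datum with $H_j(\infty)=1$. Its filtered $\varphi$-module is a sum of rank-one modules.

**Lemma 6.2.** *A tuple of data over $R=\mathcal A^\circ$ gives a frame with the attached filtered $\varphi$-modules and with $\bar A_j=\overline{H_j(\infty)}$.*

*Proof.* We seek $k_j=1+Y_j$ with $Y_j\in\varpi zM_n(R\langle z\rangle)$ such that
$$A_j=k_jH_j\,\varphi(k_{j-1}S_{j-1})^{-1}$$
contains no positive powers of $z$.

Write $[\cdot]_+$ for the part with positive exponents. The operator $\Pi_j(Y)=[YH_j]_+$ is an automorphism of $zM_n(R\langle z\rangle)$. Indeed, modulo each power of $p$ it preserves the filtration by degree and acts on the graded pieces by $H_j(\infty)$.

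Write $\varphi(k_jS_j)^{-1}=1+J_j$. Since $\varphi(z)=\varpi^{p-1}z^p$, the matrix $J_j$ is divisible by $\varpi$, and it depends contractively on $Y_j$. Our condition is
$$Y_j=-\Pi_j^{-1}\big[(1+Y_j)H_jJ_{j-1}\big]_+ .$$
It has a solution by the contraction principle.

Now $A_j\in M_n(R[z^{-1}])$ and $A_j\equiv H_j\pmod\varpi$. Since $z^{-1}=\varpi/u$, the matrix $A_j$ has entries in $R[1/u]$ and reduces to $\overline{H_j(\infty)}$.

The matrix $A_j$ differs from $H_j$ by factors in $\mathrm{GL}_n(R\langle z\rangle)$. So $z^{|\eta_j|}\det A_j$ is a polynomial of degree at most $|\eta_j|$, and it is a unit multiple in $R\langle z\rangle$ of $\prod_\zeta(z-\zeta)^{|\mu_{j,\zeta\varpi}|}$. Comparing degrees, the unit is constant. Hence $A_j$ is invertible over $R[u][1/(uE)]$.

Finally, $\Xi_j=k_jS_jz^{\ell_j}$ is horizontal with flags $F_j$. It is invertible away from $uE=0$, and it satisfies $A_j\varphi(\Xi_{j-1})=\Xi_jC_j$. ∎

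### Proof of Theorem A

It remains to make the residual Frobenius $M=H_f(\infty)\cdots H_1(\infty)$ unipotent. An invertible diagonal matrix $T$ acts on the datum at $j=f$ by
$$(\gamma,F,S)\mapsto(T\gamma,\ TF,\ TST^{-1}).$$
This replaces $M$ by $TM$.

At both of our points $M=1$. Choose an affine open $U'\subset U$ that contains both, and on which all principal minors $M_I$ of $M$ are invertible. Define $U''\subset U'\times\mathbb A^n$ by
$$\sum_{|I|=k}M_I\prod_{a\in I}T_a=\binom nk\qquad(1\le k\le n).\tag{11}$$
These equations say that $TM$ has the characteristic polynomial of the identity. The last one makes $T$ invertible.

The left sides of (11) have no common nonzero root in any geometric fibre. Indeed, if exactly $k$ coordinates of $T$ are nonzero, then the $k$-th left side is nonzero. (This observation is due to Friedland [Fr].) So the homogenized equations have no solution at infinity, and $U''\to U'$ is finite.

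Let $X''\to X'$ be the reduced generic fibres of the $p$-adic completions. The affinoid $X'$ is irreducible, because $U'$ is smooth with geometrically irreducible special fibre. Since (11) has $n$ equations, every irreducible component of $X''$ has dimension at least $\dim X'$. So every component surjects onto $X'$.

Over a point with $M=1$, the only solution of (11) is $T=1$. Hence $X''$ is connected, and it contains both of our points.

Apply Lemma 6.2 to the data over $X''$, modified by $T$. We obtain a residually constant frame. One fibre is $D^0$, and another is a sum of rank-one modules. By Proposition 2.1, the second gives a sum of crystalline characters, and so $V(D^0)$ is potentially diagonalizable. By Corollary 5.3, so is $\rho$. ∎

## 7. Proof of Theorem B

Assume the ring is nonzero, and twist so that the weights lie in $[0,h]$. The proof of Proposition 3.1 uses no genericity. It shows that $\bar\rho$ is $(2h+1)$-generic and $\tau$ is $(h+1)$-generic under either hypothesis.

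The ring is $\mathcal O$-flat with regular generic fibre [Ki2]. So it suffices to show that any two lifts $\rho$ and $\rho'$ lie on one connected component of that fibre.

Choose $L$ as in §3 with $\bar\rho|_{G_L}$ trivial, but do not enlarge $K$. Then $r=d$ and
$$\Gamma=\mathrm{Gal}(L/K)=\Delta\rtimes\langle\sigma\rangle,$$
where $\Delta$ is the inertia subgroup. The element $\sigma$ fixes $\varpi$, and $\langle\sigma\rangle$ permutes the indices $j$ freely.

**The two Kisin modules have the same reduction.** Both reductions lie in the étale $\varphi$-module of $\bar\rho|_{G_L}$. This module has homogeneous bases $\varepsilon_j$ with $\varphi(\varepsilon_{j-1})=\varepsilon_j$.

Let $\varepsilon_jY_j$ be a basis of one reduction. Then $\varphi(Y_{j-1})=Y_j\bar A_j$, where $\bar A_j$ and $u^{dh}\bar A_j^{-1}$ are integral. Comparing least valuations shows that $Y_j$ and $u^{\lfloor dh/(p-1)\rfloor}Y_j^{-1}$ are integral.

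By genericity of $\bar\rho$, the monomials $u^k\varepsilon_{j,a}$ with $0\le k\le dh/(p-1)$ have distinct degrees. So the graded lattice has a basis $u^{\ell_{j,a}}\varepsilon_{j,a}$, and the multiset of degrees, which is fixed by $\tau$, determines $\ell_j$. Thus (1) holds for both lattices with the same $\ell_j$, and no rescaling is needed.

**An equivariant family.** The inertial characters of $\bar\rho$ are distinct, so $\sigma(\varepsilon_j)=\varepsilon_{\sigma j}\bar w$ for a monomial matrix $\bar w$. Let $w$ be its Teichmüller lift. Choose lifted bases at one index in each $\sigma$-orbit, and transport them by $\sigma$ and $w^{-1}$. Then $A_{\sigma j}=wA_jw^{-1}$.

The constructions of Proposition 4.1 and the factorization (7) are canonical, so they preserve this symmetry. Let $gP$ and $g'P'$ be the resulting models of $\rho$ and $\rho'$. Consider
$$\big(g_j+s(g'_j-g_j)\big)P_j^{\rm univ}$$
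over $\{|s|\le1\}\times\prod_j Z_{j,c}$. Here $j$ runs over orbit representatives, the other matrices are defined by symmetry, and $|c|<1$ is close to $1$. The base is connected by Proposition 5.2.

The resulting frame carries descent data for $\Gamma$. In the proof of Proposition 2.1, let $G_K$ act on the periods through both $\mathcal B$ and these descent data. We obtain a family $\rho_y$ of representations of $G_K$ of type $(\mu,\tau)$.

Put $K_\infty=K(p^{1/p^\infty})$. Choose $\bar\Omega$ to be the constant solution given by the standard basis of $\bar\rho$. Then $\rho_y|_{G_{K_\infty}}$ is integral and reduces to $\bar\rho|_{G_{K_\infty}}$. Two fibres are conjugate to $\rho$ and $\rho'$ by matrices congruent to $1$. Such conjugation preserves components.

**The family lifts $\bar\rho$ on all of $G_K$.** The group $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. Hence $\bar\rho_y^{\rm ss}=\bar\rho^{\rm ss}$. We claim that $\rho_y(G_{K_\infty})=\rho_y(G_K)$.

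If not, the field cut out by $\rho_y$ meets $K_\infty$ nontrivially. It then contains $p^{1/p}$ and the $p$-th roots of unity. So the image of wild inertia has a quotient $\mathbb F_p$ on which inertia acts by $\bar\omega^{1/(p-1)}$.

On the other hand, filter that image using a stable lattice and a composition series of its reduction. The only inertial characters that occur are the $\bar\omega^{p^i(y_a-y_b)}$. Genericity excludes $\bar\omega^{1/(p-1)}$, which proves the claim.

So $\rho_y$ is integral. Its reduction has the same image as $\bar\rho$. That image is a monomial group, of order prime to $p$ because $p>n$. The reduction is therefore tame, and so it equals $\bar\rho$. Our connected family thus maps to $\mathrm{Spec}\,R^{\mu,\tau}_{\bar\rho}[1/p]$ and joins the components of $\rho$ and $\rho'$. ∎

## 8. Global consequences

**Corollary 8.1 (automorphy lifting).** *Let $F$ be an imaginary CM field with $\zeta_p\notin F$, and let $p\ge2(n+1)$. Let $r$ and $r'$ be regular algebraic polarized $n$-dimensional $p$-adic representations of $G_F$. Suppose they have the same polarized reduction, which is irreducible on $G_{F(\zeta_p)}$. Suppose both satisfy the hypotheses of Theorem A at every place above $p$. If $r'$ is automorphic of level potentially prime to $p$, then $r$ is automorphic.*

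*Proof.* By [BLGGT, Theorem 4.2.1], the conclusion holds when $r$ and $r'$ are potentially diagonalizable above $p$. Apply Theorem A. ∎

We turn to Serre weights, with the normalizations of [EG]. Let $k$ be the residue field of $K$. An irreducible characteristic-zero representation $\Theta$ of $\mathrm{GL}_n(k)$ determines a tame type $\tau(\Theta)$. Let $m_\Theta(\bar\rho)$ be the Hilbert–Samuel multiplicity of the special fibre of the potentially crystalline lifting ring of type $\tau(\Theta)$ and weights $(0,\dots,n-1)$.

The decomposition map is surjective, so each Serre weight can be written $[\sigma]=\sum_\Theta c_{\sigma,\Theta}[\bar\Theta]$ with $c_{\sigma,\Theta}\in\mathbb Z$. Fix such expressions and put
$$m_\sigma(\bar\rho)=\sum_\Theta c_{\sigma,\Theta}\,m_\Theta(\bar\rho).$$
This is the Breuil–Mézard multiplicity, and it is purely local.

Let $F/F^+$ be a CM extension, unramified at finite places and split above $p$. Let $G/F^+$ be a definite unitary group in $n$ variables attached to $F$, quasi-split at all finite places. Let $\bar r$ be automorphic for $G$ at the tame level used in [EG, §5]. Assume that $\bar r$ is unramified outside $p$, that $\bar r(G_{F(\zeta_p)})$ is adequate, and that $\zeta_p\notin\bar F^{\ker\mathrm{ad}\,\bar r}$. Write $\bar r_v$ for its local components at the places $v\mid p$ of $F^+$, and $e_v$ for their ramification indices.

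**Corollary 8.2 (Serre weights).** *Suppose each $\bar r_v$ is $e_v(2n-1)$-generic. Then $\bar r$ is automorphic of weight $\bigotimes_v\sigma_v$ at this level if and only if $m_{\sigma_v}(\bar r_v)\ne0$ for all $v\mid p$.*

This is the Breuil–Mézard form of the weight conjecture [GHS, §3]. The $\bar r_v$ may be wildly ramified.

*Proof.* We follow the argument of [GK]. Patching ([EG, §5], [CEGGPS]) gives an exact functor $M_\infty$ and an integer $c>0$ with the following properties.

- For a Serre weight $\sigma$, the module $M_\infty(\sigma)$ is zero or Cohen–Macaulay of a fixed dimension. It is nonzero exactly when $\bar r$ is automorphic of weight $\sigma$.
- Let $\Theta^\circ$ be a lattice in $\bigotimes_v\Theta_v$. Then $M_\infty(\Theta^\circ)$ is zero or maximal Cohen–Macaulay over a power series ring over the completed tensor product of the potentially semistable lifting rings of types $\tau(\Theta_v)$ and weights $(0,\dots,n-1)$.
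- If these types are multiplicity free, then $M_\infty(\Theta^\circ)$ has generic rank $c$ on each component containing an automorphic point.

By Proposition 3.1, these local rings vanish unless their types are multiplicity free. By Theorem A, all their points are potentially crystalline and potentially diagonalizable.

Every Serre weight occurs in some $\bar\Theta$, so $\bar r$ has a potentially diagonalizable automorphic lift. Genericity gives $p-1\ge n(2n-1)$, and hence $p\ge2(n+1)$. By [BLGGT, Theorem 4.4.1], every choice of local components is then realized by an automorphic lift unramified outside $p$.

So the rank is $c$ on every component, and the multiplicity of $M_\infty(\Theta^\circ/\mathfrak m)$ is $c\prod_vm_{\Theta_v}(\bar r_v)$. By additivity, the multiplicity of $M_\infty(\bigotimes_v\sigma_v)$ is $c\prod_vm_{\sigma_v}(\bar r_v)$. The first property finishes the proof. ∎

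## References

- [BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).
- [Ba1] R. Bartlett, *On the irreducible components of some crystalline deformation rings*, arXiv:1904.12548.
- [Ba2] R. Bartlett, *Potential diagonalisability of pseudo-Barsotti–Tate representations*, arXiv:2001.08660.
- [Ba3] R. Bartlett, *Degenerating products of flag varieties and applications to the Breuil–Mézard conjecture*, Selecta Math. 30 (2024).
- [BLL] R. Bartlett, B. V. Le Hung, B. Levin, with an appendix by A. Dotto, *Resolutions of spaces of crystalline representations and modularity*, arXiv:2604.17466.
- [CEGGPS] A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Paškūnas, S. W. Shin, *Patching and the $p$-adic local Langlands correspondence*, Camb. J. Math. 4 (2016).
- [EG] M. Emerton, T. Gee, *A geometric perspective on the Breuil–Mézard conjecture*, J. Inst. Math. Jussieu 13 (2014).
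- [FL] T. Feng, B. V. Le Hung, *Mirror symmetry and the Breuil–Mézard conjecture*, arXiv preprint (2023).
- [Fr] S. Friedland, *On inverse multiplicative eigenvalue problems for matrices*, Linear Algebra Appl. 12 (1975).
- [Gao] H. Gao, *A note on crystalline liftings in the $\mathbb Q_p$ case*, arXiv preprint (2015).
- [GL] H. Gao, T. Liu, *A note on potential diagonalizability of crystalline representations*, arXiv:1204.4704.
- [GHS] T. Gee, F. Herzig, D. Savitt, *General Serre weight conjectures*, J. Eur. Math. Soc. 20 (2018).
- [GK] T. Gee, M. Kisin, *The Breuil–Mézard conjecture for potentially Barsotti–Tate representations*, Forum Math. Pi 2 (2014).
- [Ke] K. Kedlaya, *Slope filtrations revisited*, Doc. Math. 10 (2005).
- [Ki1] M. Kisin, *Crystalline representations and $F$-crystals*, Progr. Math. 253 (2006).
- [Ki2] M. Kisin, *Potentially semi-stable deformation rings*, J. Amer. Math. Soc. 21 (2008).
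- [LLLM] D. Le, B. V. Le Hung, B. Levin, S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. 231 (2023).
- [PY] D. Pham, S. Yin, *On some new cases of the Breuil–Mézard conjecture for $\check G$-crystalline representations*, arXiv:2612.15926.
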